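\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\HH}{\operatorname{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cotor}{\operatorname{Cotor}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\FI}{\mathrm{FI}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\dquot}{/\hspace{-3pt}/}

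\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Stabilized diffeomorphism groups of $4$-manifolds]{Homotopy groups of stabilized diffeomorphism groups of $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all rational homotopy groups of the diffeomorphism group of a closed simply connected $4$-manifold, relative to a disk, after stabilization by connected sums with $S^2\times S^2$. We also prove that each higher homotopy group of the unstabilized group has finitely generated image in that of the stabilized one. The main tool is a disjunction theorem for $2$-spheres in $4$-manifolds, which takes the place of the codimension three arguments used in higher dimensions.
\end{abstract}

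\maketitle

\section{Introduction} \label{sec:intro}
Several theorems of high dimensional topology hold for smooth $4$-manifolds once connected sums with $S^2\times S^2$ are allowed. The first example was Wall's classification of simply connected $4$-manifolds up to such sums \cite{Wall1}, and the second was the corresponding classification of their diffeomorphisms up to isotopy. This paper is about families with an arbitrary number of parameters.

Throughout, $M$ is a closed, oriented, simply connected smooth $4$-manifold, and
$$M_g = M\,\#\,g(S^2\times S^2),\qquad N_g = M_g\setminus \interior D,$$
with $D$ a $4$-disk. We obtain $N_{g+1}$ by attaching $(S^3\times[0,1])\#(S^2\times S^2)$ to $N_g$. Let $\Diff_D(M_g)$ be the group of diffeomorphisms that are the identity near $D$. The union of the sequence
$$\Diff_D(M)\subset \Diff_D(M_1)\subset \Diff_D(M_2)\subset \ldots$$
is denoted $\Diff_D(M_\infty)$. It consists of the compactly supported diffeomorphisms of $N_\infty=\bigcup N_g$. By work of Wall, Kreck and Quinn \cite{Wall2,Kreck,Quinn},
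\begin{equation} \label{eq:pi0}
\pi_0\Diff_D(M_\infty)\cong \colim_g \OO(\HH_2(M_g;\ZZ));
\end{equation}
see \cite{GGHKP} for a correction to \cite{Quinn}, and \cite{Saeki,OP} for the version relative to a boundary. Thus the subgroup $T\subset\Diff_D(M_\infty)$ that acts trivially on homology is the identity component.

For connected sums of $S^d\times S^d$ with $d>2$, Berglund and Madsen \cite{BM} used surgery and Morlet's lemma of disjunction to find the rational homotopy groups of the diffeomorphism group in degrees up to about $d$. Galatius and Randal-Williams \cite{GRW1,GRW2} determined the homology of the classifying space for large genus. Kupers and Randal-Williams \cite{KRW1,KRW2,KRW3} passed from this to Torelli groups and to homotopy groups. To do so they first proved, by embedding calculus, that the rational cohomology of the Torelli group is an algebraic representation. Both Morlet's lemma and the convergence of embedding calculus require the middle dimensional spheres to have codimension at least three.

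In dimension four the homology of $B\Diff_D(M_\infty)$ is still given by \cite{GRW2}. This does not determine the higher homotopy groups, because the group \eqref{eq:pi0} acts on them non-trivially, and to our knowledge none of them has been computed. Before stabilization the high dimensional pattern is known to fail. There is no homological stability \cite{KL}, and $\pi_k\Diff(M)$ can be infinitely generated for every $k\geq 1$ \cite{Baraglia,AR}; see \cite{Konno} for a survey. Our first result is that only a finitely generated quotient survives stabilization. Let
$$\overline{\pi}_k(M) = \operatorname{im}\big(\pi_k\Diff_D(M)\rightarrow \pi_k\Diff_D(M_\infty)\big).$$

\begin{theorem} \label{thm:finite}
For every $k\geq 1$ the abelian group $\overline{\pi}_k(M)$ is finitely generated. The group $\pi_k\Diff_D(M_\infty)$ is finitely generated as a module over the group of finitary permutations of the summands $S^2\times S^2$.
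\end{theorem}

The rational structure can be described completely. Put $H_g=\HH_2(M_g;\QQ)$ and $H=\bigcup H_g$. We identify $H_g$ with $\HH^2(M_g;\QQ)$ and write $\langle\,,\,\rangle$ for the intersection form. Let $\pi\colon E\rightarrow B$ be an $M_g$-bundle with structure group $T\cap\Diff_D(M_g)$. Each $v\in H_g$ extends uniquely to a class in $\HH^2(E,B\times D;\QQ)$, and integration along the fiber gives classes
\begin{equation} \label{eq:classes}
\mu(u,v,w)=\pi_!(uvw),\qquad p(v)=\pi_!(p_1v)
\end{equation}
in $\HH^2(B;\QQ)$. Here $p_1$ is the Pontryagin class of the vertical tangent bundle.

Now regard $\mu(u,v,w)$ and $p(v)$ as indeterminates of degree $2$, multilinear and symmetric in their arguments. Let $(z_i)$ and $(z^i)$ be dual bases of $H_g$, and define $R_g$ to be the quotient of the resulting polynomial ring by the relations
\begin{equation} \label{eq:assoc}
\sum_i\mu(t,u,z_i)\mu(z^i,v,w)=\sum_i\mu(t,v,z_i)\mu(z^i,u,w).
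\end{equation}
They say that $u*v=\sum_i\mu(u,v,z_i)z^i$ is an associative product on $R_g\otimes H_g$. In this algebra put
$$p_1=\sum_i p(z_i)z^i,\qquad e=\sum_i z_i*z^i.$$
For a monomial $c=c_1\cdots c_s$ with $s\geq2$ and $c_j\in H_g\cup\{p_1,e\}$, set
$$\kappa_c=\langle c_1*\ldots*c_{s-1},c_s\rangle\in R_g,$$
and extend linearly. Finally, let $\cL_i$ be the Hirzebruch polynomial of degree $4i$, evaluated at $p_2=e^2$ and $p_j=0$ for $j>2$, and let
\begin{equation} \label{eq:A}
A_g=R_g/(\kappa_{\cL_2},\kappa_{\cL_3},\ldots).
\end{equation}
Orthogonal projection $H_{g+1}\rightarrow H_g$ induces $R_{g+1}\rightarrow R_g$ and $A_{g+1}\rightarrow A_g$. Taking graded duals we get coalgebras
$$R_*=\colim_g R_g^\vee,\qquad A_*=\colim_g A_g^\vee.$$

\begin{theorem} \label{thm:homology}
The classes \eqref{eq:classes} induce an isomorphism of graded coalgebras
$$\HH_*(BT;\QQ)\cong A_*.$$
\end{theorem}

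The quadratic relations of $A_g$ are \eqref{eq:assoc} and $7\langle e,e\rangle=\langle p_1,p_1\rangle$. Let $\ft_g$ be the quadratic dual Lie algebra. It is generated by $U_g=\Sym^3H_g\oplus H_g$ in degree $1$, and its relations are the elements of $\Sym^2U_g$ on which these quadrics vanish. Put $\ft=\colim_g\ft_g$. We can now state the main theorem.

\begin{theorem} \label{thm:main}
The Lie subalgebra of $\pi_{*>0}\Diff_D(M_\infty)\otimes\QQ$ generated by $\pi_1$ under the Samelson product is isomorphic to $\ft$. The quotient is one-dimensional in each of the degrees $6,10,14,\ldots$ and zero in all other degrees. For fixed $M$ and $k\geq1$ and all sufficiently large $g$,
$$\overline{\pi}_k(M_g)\otimes\QQ\cong\left\{\begin{array}{ll}(\ft_g)_k\oplus\QQ, & \mbox{if $k\equiv2\,(4)$ and $k>2$,}\\ (\ft_g)_k, & \mbox{otherwise.}\end{array}\right.$$
\end{theorem}

For example, with $S_{2,2}$ the Schur functor of the partition $(2,2)$,
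\begin{equation} \label{eq:low}
\begin{aligned}
\pi_1\Diff_D(M_\infty)\otimes\QQ&\cong\Sym^3H\oplus H,\\
\pi_2\Diff_D(M_\infty)\otimes\QQ&\cong S_{2,2}H\oplus\QQ.
\end{aligned}
\end{equation}
In particular, a loop of diffeomorphisms has finite order after stabilization if and only if the forms $\mu$ and $p$ of the associated bundle over $S^2$ vanish.

The geometric part of the proof is in \S\ref{sec:disjunction}. We fix $r$ orthogonal hyperbolic sublattices of $\HH_2(N_\infty;\ZZ)$ and consider the complex of disjoint connected summands that realize some of them. In higher dimensions the Whitney trick makes such a complex $(r-2)$-connected. This is false in dimension four, but we show that the connectivity tends to infinity with $r$. The point is to build a null-homotopy on a cubical grid, using different sublattices for nearby cubes. The spheres to be avoided at each step then span a unimodular lattice, and Casson's finger moves make their complement simply connected. It follows that the orthogonal group acts on $\HH_k(BT)$ like a polynomial functor. In \S\ref{sec:finite} we combine this with \cite{GRW2} to prove Theorem \ref{thm:finite} and the algebraicity of $\HH_k(BT;\QQ)$. Theorems \ref{thm:homology} and \ref{thm:main} are proved in \S\ref{sec:homology} and \S\ref{sec:homotopy}.

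Several ideas are borrowed. The use of a complex of submanifolds in prescribed homology classes to obtain nilpotence of an action on homology follows Gaifullin's work on Torelli groups of surfaces \cite{Gaifullin}. The ring $A_g$ is the four-dimensional form of the ring in \cite{KRW1}, and the passage from algebraicity to cohomology, by Borel's theorem and invariant theory, is also from that paper. Theorem \ref{thm:main} uses the Koszul property proved in \cite{KRW3,FNW} and a chain level version of Hain's relative completion \cite{Hain}.

\section{Disjunction in dimension four} \label{sec:disjunction}
Homology has integer coefficients in this section. Let $a_i,b_i$ be the standard basis of the homology of the $i$'th summand $S^2\times S^2$. Let $\Gamma_g=\OO_{g,g}(\ZZ)$ be the isometry group of the span of $a_1,b_1,\ldots,a_g,b_g$, acting trivially on the orthogonal complement in $\HH_2(N_\infty)$, and let $\Gamma=\bigcup\Gamma_g$. The \emph{support} of $\gamma\in\Gamma$ is the set of $i$ such that $\gamma$ moves $a_i$ or $b_i$. The elements with support in $\{g+1,g+2,\ldots\}$ form a subgroup $\Gamma_{>g}\cong\Gamma$. For orthogonal isotropic classes $x,y$ we have the transvection
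$$E(x,y)\colon z\mapsto z+\langle z,x\rangle y-\langle z,y\rangle x.$$

Fix $m\geq1$ and let $W$ be the complement of an open disk in $\#^m(S^2\times S^2)$. Every isometry of $\HH_2(W)$ is induced by a diffeomorphism that is the identity near $\partial W$ \cite{Wall2}. In particular, every element of $\Gamma_{>g}$ is induced by a diffeomorphism with compact support in $N_\infty\setminus N_g$, and $\Gamma$ acts on $\HH_*(BT)$ by conjugation.

\subsection{Cores and finger moves}
The manifold $W$ is a regular neighborhood of its \emph{core} $C$, the union of the $m$ standard pairs of spheres and $m-1$ arcs joining them. Fix isometric embeddings
$$\alpha_1,\ldots,\alpha_r\colon\HH_2(W)\rightarrow\HH_2(N_\infty)$$
with mutually orthogonal images. A smooth embedding $f\colon W\rightarrow N_\infty$ has \emph{color} $i$ if it induces $\alpha_i$, and $f(C)$ is called its core. All embeddings considered below have a color. Embeddings with disjoint cores have different colors.

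Finitely many cores are in \emph{general position} if distinct cores meet only in transverse double points of their spheres. A collection of embeddings is \emph{negligible} if the colors are distinct, the cores are in general position, and the complement of the union of the cores is simply connected. Collections with disjoint cores are negligible, since each meridian bounds a disk parallel to the dual sphere.

Let $Y$ be the complement of cores in general position with distinct colors, and let $s$ be the total number of spheres. By duality there is an exact sequence
$$\HH_2(Y)\rightarrow\HH_2(N_\infty)\rightarrow\ZZ^s\rightarrow\HH_1(Y)\rightarrow0,$$
where the second map records intersection numbers with the spheres. The spheres form a basis of a unimodular lattice, so this map is onto. Hence
\begin{equation} \label{eq:complement}
\HH_1(Y)=0,\ \mbox{and every class orthogonal to the spheres lifts to $\HH_2(Y)$.}
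\end{equation}

\begin{lemma} \label{lemma:realize}
If the color $i$ does not occur in a negligible collection, then there is an embedding of color $i$ into the complement $Y$ of its cores.
\end{lemma}

\begin{proof}
Lift $\alpha_i$ to $\HH_2(Y)$ by \eqref{eq:complement}, and let $x_l,y_l$, $1\leq l\leq m$, be the images of the standard basis. Choose $h$ so that the interior of $N_h$ contains the cores and cycles representing these classes. Then $Y\cap N_h$ is simply connected, and $Y\cap N_{h+m}$ is its connected sum with $m$ copies of $S^2\times S^2$.

Put $a=a_{h+l}$ and $b=b_{h+l}$. For an isotropic class $z\in\HH_2(Y\cap N_h)$, Wall \cite{Wall2} realizes $E(a,z)$ and $E(b,z)$ by diffeomorphisms. He views the summand as the result of surgery on a circle, and moves the circle by an isotopy that sweeps out $z$. This construction has compact support in $Y$. The maps $E(a,y_l)$ and $E(b,x_l)$ act by the two elementary matrices on the span of $a$ and $x_l$, dually on the span of $b$ and $y_l$, and trivially on the orthogonal complement. A word in them therefore carries $(a,b)$ to $(x_l,y_l)$. Do this for each $l$, and apply the resulting diffeomorphism to the standard copy of $W$ in $N_{h+m}\setminus N_h$.
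\end{proof}

We recall Casson's finger move \cite{Casson}. Given a configuration of spheres in general position and an arc from one sphere to another with interior in the complement, push the first sphere along the arc and through the second. The fundamental group of the complement is replaced by its quotient by the relation $[x,y]=1$, where $x$ and $y$ are the meridians at the two ends, based along the arc. Every pair of based meridians of the two spheres arises, up to simultaneous conjugation, from some arc. If the spheres belong to different cores, the move is an isotopy of the first embedding.

\begin{lemma} \label{lemma:finger}
Let $\cE_1,\ldots,\cE_l$ be negligible collections, and let $f$ be an embedding whose color occurs in none of them. Suppose that all the cores involved are in general position. Then $f$ is isotopic to an embedding $f'$ such that every $\cE_j\cup\{f'\}$ is negligible, and such that $f'(C)$ misses each core of $\bigcup\cE_j$ that $f(C)$ misses.
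\end{lemma}

\begin{proof}
Let $G$ be the fundamental group of the complement of the cores of $\cE_1\cup\{f\}$. It is finitely generated. Let $X\subset G$ be the set of all based meridians of spheres in $f(C)$, and let $X'$ be the set of all based meridians of those spheres of $\cE_1$ that meet $f(C)$. Both sets are invariant under conjugation.

The set $X$ generates $G$ because $\cE_1$ is negligible. Let $S$ be a sphere in $f(C)$. A nearby parallel copy of its dual sphere meets $f(C)$ in a single point, which lies on $S$. Its other intersections with the cores are on spheres that meet $f(C)$. So a meridian of $S$ is a product of elements of $X'$ and their inverses, and $X'$ generates $G$ as well.

The relations $[x,x']=1$ for $x\in X$, $x'\in X'$ therefore make $G$ abelian, and hence trivial by \eqref{eq:complement}. As $G$ is finitely generated, finitely many of them suffice. Perform the corresponding finger moves on $f$, along arcs that avoid all the other cores. This makes $\cE_1\cup\{f\}$ negligible, and it only creates intersections with cores that $f(C)$ already meets.

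Repeat for $\cE_2,\ldots,\cE_l$. A later move changes an earlier configuration by an isotopy or by a finger move, so its complement stays simply connected.
\end{proof}

\subsection{The complex of colored embeddings}
Let $J^\delta$ be the simplicial complex whose vertices are the embeddings of colors $1,\ldots,r$, and whose simplices are the collections with disjoint cores.

\begin{proposition} \label{prop:discrete}
Let $\sigma$ be a simplex of $J^\delta$, possibly empty, with $|\sigma|$ vertices. If $r\geq5^{k+1}+k+1+|\sigma|$, then the link of $\sigma$ is $k$-connected.
\end{proposition}

\begin{proof}
The link is non-empty by Lemma \ref{lemma:realize}. Let $0\leq j\leq k$ and let $\varphi$ be a map from $\partial I^{j+1}$ to a finite subcomplex of the link of dimension at most $j$. For a vertex $u$ of this subcomplex, let $K_u\subset\partial I^{j+1}$ be the set where the $u$-coordinate of $\varphi$ is at least $1/(j+1)$. These closed sets cover $\partial I^{j+1}$. For $u\in\sigma$ put $K_u=I^{j+1}$. We call all these vertices \emph{old}.

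Divide $I^{j+1}$ into small congruent closed cubes. For a cube $Q$, let $\cN(Q)$ consist of the cubes that meet $Q$ and the old vertices $u$ such that $K_u$ meets $Q$. Let $\cN^2(Q)$ be the union of the sets $\cN(Q')$ over the cubes $Q'$ that meet $Q$. By Lebesgue's lemma, if the mesh is small, then the old vertices in each $\cN^2(Q)$ span a simplex with at most $j+1+|\sigma|$ vertices. The set $\cN^2(Q)$ contains at most $5^{j+1}$ cubes, including $Q$. We may therefore color the cubes one at a time, so that $Q$ differs in color from all other members of $\cN^2(Q)$. Then the members of each $\cN(Q)$ have distinct colors.

We next assign to the cubes, one at a time, embeddings $f_Q$ of the chosen colors. An old vertex is regarded as assigned to itself from the start. We maintain two conditions.
\begin{enumerate}
\item[(i)] The core of $f_Q$ misses the cores assigned to the other members of $\cN(Q)$.
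\item[(ii)] For every cube $Q'$, the embeddings assigned so far to members of $\cN(Q')$ form a negligible collection.
\end{enumerate}
Condition (ii) holds initially, since the old vertices in $\cN(Q')$ have disjoint cores.

Let $Q$ be the next cube. By (ii) for $\cN(Q)$ and Lemma \ref{lemma:realize}, there is an $f_Q$ satisfying (i). Perturb it so that its core is transverse to all earlier cores and misses the finitely many intersection points created at earlier steps. The cores assigned in $\cN^2(Q)$ are then in general position, because the old ones among them are disjoint. Apply Lemma \ref{lemma:finger} to the collections previously assigned in the sets $\cN(Q')$ that contain $Q$. This restores (ii) and preserves (i). A last small perturbation of the same kind affects neither condition.

When all cubes have been treated, enlarge the cubes and the sets $K_u$ to open sets with the same nerve. By (i), a partition of unity subordinate to the enlarged cubes defines a map $\psi$ from $I^{j+1}$ to the link. A partition of unity on $\partial I^{j+1}$ subordinate to sufficiently small enlargements of the $K_u$, $u\notin\sigma$, defines a map $\varphi'$ linearly homotopic to $\varphi$. By (i), the points $\varphi'(x)$ and $\psi(x)$ lie in a common simplex for each $x\in\partial I^{j+1}$. Hence $\varphi$ is null-homotopic.
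\end{proof}

Let $J_p$ be the space of $(p+1)$-tuples of embeddings with increasing colors and disjoint images, in the $C^\infty$-topology. These form a semi-simplicial space. Let $J$ be its realization.

\begin{theorem} \label{thm:disjunction}
If $r\geq5^{k+1}+2k+2$, then $J$ is $k$-connected.
\end{theorem}

\begin{proof}
We pass from the discrete complex to the topological one as in \cite[\S5]{GRW1}. Let $J'_p\supset J_p$ be the space of tuples with disjoint cores. Shrinking $W$ towards $C$ shows that the inclusion is a weak equivalence, so it suffices to treat the realization $J'$.

Let $D_{p,q}\subset J'_p\times J^\delta_q$ be the open subspace where all $p+q+2$ cores are disjoint. The projection $\|D_{p,\bullet}\|\rightarrow J'_p$ is a Serre microfibration, and a microfibration with $k$-connected fibers is $(k+1)$-connected \cite[\S2]{GRW1}. The fibers are links of $p$-simplices in $J^\delta$, so they are $k$-connected for $p\leq k$ by Proposition \ref{prop:discrete}. Thus $\|D_{\bullet,\bullet}\|\rightarrow J'$ is $k$-connected. This map is linearly homotopic to the composite $\|D_{\bullet,\bullet}\|\rightarrow|J^\delta|\rightarrow J'$, and $J^\delta$ is $k$-connected.
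\end{proof}

\subsection{The action on the homology of $BT$}
We say that a $\Gamma$-module $V$ has \emph{degree less than $r$} if
\begin{equation} \label{eq:degree}
(\gamma_r-1)\cdots(\gamma_1-1)V=0
\end{equation}
whenever $\gamma_1,\ldots,\gamma_r\in\Gamma$ have pairwise disjoint supports.

\begin{proposition} \label{prop:degree}
The $\Gamma$-module $\HH_k(BT)$ has degree less than $5^k+2k$.
\end{proposition}

\begin{proof}
We may assume $k\geq1$. Put $r=5^k+2k$. Enlarge the supports of $\gamma_1,\ldots,\gamma_r$ to disjoint sets of the same size $m$, and let $\alpha_i$ be the corresponding standard embeddings of $\HH_2(W)$. Choose $\phi_i\in\Diff_D(M_\infty)$ inducing $\gamma_i$, and a diffeomorphism $\rho_i$ of $W$, equal to the identity near $\partial W$, inducing $\alpha_i^{-1}\gamma_i\alpha_i$.

The group $T$ acts on $J$. By Theorem \ref{thm:disjunction}, the map from the Borel construction $J\dquot T$ to $BT$ is onto on $\HH_k$. Define an automorphism $\Phi_i$ of the action groupoid as follows. On $T$ it is conjugation by $\phi_i$. On $J$ it replaces an embedding $f$ by $\phi_if\rho_i^{-1}$ if $f$ has color $i$, and by $\phi_if$ otherwise. It covers the action of $\gamma_i$ on $BT$.

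Let $O_i\subset J$ be the open set where an embedding $f_i$ of color $i$ has positive weight. For $x\in O_i$, let $\psi_x$ be the diffeomorphism $f_i\rho_if_i^{-1}$, extended by the identity. It induces $\gamma_i$ and fixes the other embeddings of $x$. So $\phi_i\psi_x^{-1}$ belongs to $T$ and carries $x$ to $\Phi_i(x)$. Since $\psi_{tx}=t\psi_xt^{-1}$ for $t\in T$, this is a natural transformation from the identity to $\Phi_i$ over $O_i$. The resulting homotopy on $O_i\dquot T$ does not change any weights.

Put $Z_i=(O_i\cup\ldots\cup O_r)\dquot T$. By excision and the homotopy just constructed, $\Phi_i$ acts as the identity on $\HH_k(Z_i,Z_{i+1})$. Hence $\gamma_i-1$ carries the image of $\HH_k(Z_i)$ in $\HH_k(BT)$ into the image of $\HH_k(Z_{i+1})$. Since $Z_1=J\dquot T$ and $Z_{r+1}$ is empty, \eqref{eq:degree} follows.
\end{proof}

\section{Finite generation and algebraicity} \label{sec:finite}
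Let $\Sigma\subset\Gamma$ be the group of finitary permutations of the summands, and let $\Sigma_{>g}=\Sigma\cap\Gamma_{>g}$. A $\Gamma$-module is \emph{admissible} if each element is fixed by some $\Gamma_{>g}$, and similarly for $\Sigma$-modules. The elements of $\Gamma_{>g}$ have representatives that commute with $\Diff_D(M_g)$. So the homotopy and homology groups of $BT$ are admissible, as are the homology groups of its Postnikov stages.

We use the following facts about $\Gamma_h$ for $h\geq3$. The image of the Chevalley group $\Spin_{h,h}(\ZZ)$ in $\Gamma_h$ is the common kernel of the determinant and the spinor norm. The quotient is $(\ZZ/2)^2$, and $\Gamma_1$ maps onto it. The group $\Spin_{h,h}(\ZZ)$ is generated by root elements \cite{Steinberg}, and these map to the transvections $E(x,y)$ with $x$ and $y$ basis vectors from different summands. In particular, $\Gamma$ is generated by the $\Sigma$-conjugates of a finite subset of $\Gamma_2$.

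\subsection{Admissible modules}
An $\FI$-module is a functor from finite sets and injections to abelian groups. An admissible $\Sigma$-module $V$ is the colimit of the $\FI$-module $g\mapsto V^{\Sigma_{>g}}$. By \cite[Theorem A]{CEFN}, submodules of finitely generated $\FI$-modules are finitely generated. The next lemma lists standard consequences; compare \cite{KM}.

\begin{lemma} \label{lemma:FI}
Let $V$ and $V'$ be finitely generated admissible $\Sigma$-modules.
\begin{enumerate}
\item[(i)] Submodules of $V$, and the modules $V\otimes V'$, $\Tor(V,V')$ and $\HH_j(K(V,n))$ for $n\geq2$, are finitely generated. Also $V$ is finitely generated over each $\Sigma_{>g}$.
\item[(ii)] The $\FI$-module $g\mapsto V^{\Sigma_{>g}}$ is finitely generated. It agrees for large $g$ with any finitely generated $\FI$-module whose colimit is $V$.
\item[(iii)] If the action on $V$ extends to an admissible action of $\Gamma$, then $\HH_j(\Gamma;V)$ is a finitely generated abelian group for every $j$.
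\end{enumerate}
\end{lemma}

\begin{proof}
(i) The module $V$ is a quotient of a finite sum $P$ of modules $\ZZ[\Sigma/\Sigma_{>g}]$. These are the colimits of the free $\FI$-modules, which gives the claim about submodules. A finite product of sets $\Sigma/\Sigma_{>g}$ has finitely many orbits under each $\Sigma_{>h}$. This gives the claims about restriction and tensor products. If $P'$ is the kernel of $P\rightarrow V$, then $\Tor(V,V')\subset P'\otimes V'$.

The space $K(P,n)$ is a weak product of copies of $K(\ZZ,n)$. Filter it by the number of non-trivial coordinates. In a given range of degrees only finitely many filtration quotients contribute, and each is a wedge of spaces of finite type indexed by a set with finitely many orbits. So $\HH_j(K(P,n))$ is finitely generated. For $K(V,n)$ use the fibration $K(P,n)\rightarrow K(V,n)\rightarrow K(P',n+1)$ and downward induction on $n$, in a fixed range of degrees.

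(ii) Let $F$ be a finitely generated $\FI$-module with colimit $V$. The torsion submodule of a finitely generated $\FI$-module, consisting of the elements that die in the colimit, vanishes in large degrees. So we may assume that $F(g)\subset V^{\Sigma_{>g}}$ for all $g$. The $\FI$-module $h\mapsto F(h+1)/F(h)$ is finitely generated, so it has no torsion in degrees $h\geq h_0$, say. Let $v\in F(h+1)$ be fixed by $\Sigma_{>g}$, with $h\geq g$. Since $v$ is fixed by the transposition of $h+1$ and $h+2$, its class in $F(h+1)/F(h)$ is torsion. It follows that $V^{\Sigma_{>g}}\subset F(\max(g,h_0))$.

(iii) The groups $F(g)=V^{\Gamma_{>g}}$ form a coefficient system for the groups $\Gamma_g$, with colimit $V$. Its underlying $\FI$-module is finitely generated by (ii). It therefore has finite degree in the sense of \cite{RWW}: the kernel of the map to its shift vanishes for large $g$, and the cokernel is generated in lower degrees. By twisted homological stability for unitary groups \cite[\S5]{RWW}, $\HH_j(\Gamma;V)\cong\HH_j(\Gamma_g;F(g))$ for large $g$. This is finitely generated, since $F(g)$ is a finitely generated abelian group and arithmetic groups have classifying spaces of finite type \cite{BS}.
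\end{proof}

\begin{lemma} \label{lemma:criterion}
Let $V$ be an admissible $\Gamma$-module of degree less than $r$. If the coinvariants $V_{\Gamma_{>g}}$ are finitely generated for all $g\geq0$, then $V$ is finitely generated over $\Sigma$.
\end{lemma}

\begin{proof}
We use induction on $r$. For $r=0$ the module is zero. For $\gamma\in\Gamma_2$, the $\Gamma_{>2}$-module $(\gamma-1)V$ is a quotient of $V$ and has degree less than $r-1$. By induction it is finitely generated over $\Sigma_{>2}$. The kernel of $V\rightarrow V_\Gamma$ is the sum of the subgroups $(\gamma-1)V$ as $\gamma$ runs through any generating set of $\Gamma$. Taking the $\Sigma$-conjugates of a finite subset of $\Gamma_2$, we see that this kernel is finitely generated over $\Sigma$.
\end{proof}

\subsection{Moduli spaces with marked homology}
Let $\cM_g$ be the classifying space of the preimage of $\Gamma_{>g}$ in $\Diff_D(M_\infty)$, so that there is a fibration
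\begin{equation} \label{eq:fibration}
BT\rightarrow\cM_g\rightarrow B\Gamma_{>g}.
\end{equation}
Put $\Lambda=\HH_2(M_g;\ZZ)$, and let $\Theta_g$ be the homotopy pullback of
$$B\SO(4)\rightarrow K(\ZZ/2,2)\leftarrow K(\Lambda,2),$$
where the maps are $w_2$ and $w_2(M_g)$. Let $MT\theta_g$ be the Thom spectrum of the negative of the bundle classified by $\theta_g\colon\Theta_g\rightarrow B\OO(4)$.

\begin{theorem}[Galatius, Randal-Williams] \label{thm:GRW}
The Pontryagin--Thom map $\cM_g\rightarrow\Omega_0^\infty MT\theta_g$ is an integral homology isomorphism.
\end{theorem}

This is an instance of \cite[Theorem 1.5]{GRW2}, which holds in dimension four; see \cite{KK} for an earlier application there. That theorem concerns the moduli space of $\theta$-manifolds with fixed boundary and $2$-connected structure map, stabilized by $S^2\times S^2$. To compare it with $\cM_g$, give $N_h$, $h\geq g$, the $\theta_g$-structure that induces the orthogonal projection $\HH_2(N_h;\ZZ)\rightarrow\Lambda=\pi_2\Theta_g$. Its structure map is $2$-connected. The fiber of $\Theta_g\rightarrow B\SO(4)$ is connected and has no homotopy above degree $2$, and $(N_h,\partial N_h)$ is $1$-connected. So the space of $\theta_g$-structures relative to the boundary is homotopy discrete, and its components are distinguished by their images in $\Hom(\HH_2(N_h;\ZZ),\Lambda)$. The stabilizer of the projection is the preimage of $\Gamma_h\cap\Gamma_{>g}$. Thus $\cM_g$ is a component of the stabilized moduli space.

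In particular, the groups $\HH_j(\cM_g;\ZZ)$ are finitely generated. The ring $F_g=\HH^*(\cM_g;\QQ)$ is polynomial on the Miller--Morita--Mumford classes $\pi_!(c)$, where $c$ runs through the monomials of degree greater than $4$ in
\begin{equation} \label{eq:Theta}
\HH^*(\Theta_g;\QQ)=\QQ[p_1,e]\otimes\Sym H_g.
\end{equation}

\begin{proposition} \label{prop:fg}
The $\Sigma$-module $\HH_k(BT;\ZZ)$ is finitely generated for every $k$.
\end{proposition}

\begin{proof}
Assume this in degrees less than $k$, and consider the Serre spectral sequence of \eqref{eq:fibration}. By Lemma \ref{lemma:FI}(i) and (iii), the groups $E^2_{j,q}$ are finitely generated for $q<k$. The abutment is finitely generated in each degree. Hence so is $E^2_{0,k}=\HH_k(BT;\ZZ)_{\Gamma_{>g}}$, for every $g$. Now apply Proposition \ref{prop:degree} and Lemma \ref{lemma:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
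By \eqref{eq:pi0} the space $BT$ is simply connected, and $\pi_k\Diff_D(M_\infty)=\pi_{k+1}BT$ for $k\geq1$. Suppose that $\pi_jBT$ is finitely generated over $\Sigma$ for $j\leq k$. By Lemma \ref{lemma:FI}(i) and the Serre spectral sequence, so are the homology groups of the $k$'th Postnikov stage $P_k$. Proposition \ref{prop:fg} then shows that $\pi_{k+1}BT\cong\HH_{k+2}(P_k,BT)$ is finitely generated. The subgroup $\overline{\pi}_k(M)$ is fixed by $\Sigma$, so it is a finitely generated abelian group by Lemma \ref{lemma:FI}(ii).
\end{proof}

\subsection{Algebraic representations}
Call a $\QQ[\Gamma]$-module \emph{algebraic} if it is admissible and, for every $h\geq3$, it is a union of finite dimensional $\Gamma_h$-modules that extend to representations of the algebraic group $\OO_{h,h}$. Recall that $\Gamma_h$ is Zariski dense in $\OO_{h,h}$.

\begin{proposition} \label{prop:algebraic}
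The module $V=\HH_k(BT;\QQ)$ is algebraic.
\end{proposition}

\begin{proof}
The $\Gamma_h$-modules $V(h)=V^{\Gamma_{>h}}$ exhaust $V$, and they are finite dimensional by Proposition \ref{prop:fg} and Lemma \ref{lemma:FI}(ii). Suppose that $V$ has degree less than $r$, and let $h\geq2r+2$.

We first show that $E(a_1,a_2)$ is unipotent on $V(h)$. Let $L$ be the lattice spanned by $a_1,\ldots,a_h$. The abelian group $\Lambda^2L$ acts by $x\wedge y\mapsto E(x,y)$. Let $\chi$ be the character of a common eigenvector in $V(h)\otimes\CC$, and suppose that $\chi(a_1\wedge a_2)\neq1$. For $1\leq i\leq r$, the alternating product of the four numbers
$$\chi\big((a_{2i+1}+\epsilon a_1)\wedge(a_{2i+2}+\epsilon'a_2)\big),\qquad\epsilon,\epsilon'\in\{0,1\},$$
is $\chi(a_1\wedge a_2)$. So one of them, say $\chi(x_i\wedge y_i)$, is not $1$. The vectors $x_1,y_1,\ldots,x_r,y_r$ are part of a basis of $L$. Hence a single element of $\operatorname{GL}(L)\subset\Gamma_h$ conjugates the $E(x_i,y_i)$ to elements with disjoint supports. This contradicts \eqref{eq:degree}.

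It follows that all root elements of $\Spin_{h,h}(\ZZ)$ are unipotent on $V(h)$. By superrigidity \cite{Margulis}, the action of this group on $V(h)\otimes\CC$ agrees with an algebraic representation of $\Spin_{h,h}$ on a subgroup of finite index. A unipotent operator is determined by any positive power, so the two actions agree on root elements, and hence everywhere. The algebraic representation is therefore defined over $\QQ$, and it factors through $\SO_{h,h}$.

Finally, $\gamma\in\Gamma_h$ acts on $V(h)\subset V(2h)$ in the same way as $\gamma\oplus\gamma\in\Gamma_{2h}$. The latter lies in the image of $\Spin_{2h,2h}(\ZZ)$. So the $\Gamma_h$-module $V(h)$ is contained in the restriction of an algebraic representation along the diagonal $\OO_{h,h}\rightarrow\SO_{2h,2h}$.
\end{proof}

\begin{lemma} \label{lemma:detect}
A map of algebraic modules is an isomorphism if it induces an isomorphism on $\Gamma_{>g}$-coinvariants for every $g$.
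\end{lemma}

\begin{proof}
An algebraic module $V$ is semisimple over $\Gamma_h\cap\Gamma_{>g}$ for large $h$. Passing to the colimit over $h$, we see that $V\mapsto V_{\Gamma_{>g}}$ is exact and that $V^{\Gamma_{>g}}\rightarrow V_{\Gamma_{>g}}$ is injective. So the kernel and cokernel of the map have no $\Gamma_{>g}$-invariants for any $g$. Being admissible, they vanish.
\end{proof}

\section{Characteristic classes and the homology of $BT$} \label{sec:homology}
From now on coefficients are rational unless otherwise indicated. We begin with two classical results.

\begin{theorem}[Borel \cite{Borel1,Borel2}, see also \cite{Tshishiku}] \label{thm:borel}
The ring $\HH^*(\Gamma)$ is polynomial on classes $x_i$ of degree $4i$, $i\geq1$. Given $n$, for all sufficiently large $g$ and all algebraic representations $V$ of $\OO_{g,g}$, the natural map
$$\HH_j(\Gamma_g;V)\rightarrow\HH_j(\Gamma)\otimes V_{\Gamma_g}$$
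is an isomorphism for $j\leq n$.
\end{theorem}

By the signature theorem for families \cite{Atiyah}, the generators can be chosen so that $x_i$ pulls back to $\pi_!(\cL_{i+1})$ for every smooth $M_h$-bundle with monodromy in $\Gamma_h$.

\subsection{The relations}
We verify the relations of $R_h$ with twisted coefficients, since this is needed in \S\ref{sec:homotopy}.

\begin{lemma} \label{lemma:relations}
Let $\pi\colon E\rightarrow B$ be a bundle with structure group $\Diff_D(M_h)$, and let $\mathcal{H}$ be the local system of the second cohomology groups of the fibers. Let $\cO$ be a local system of commutative $\QQ$-algebras with an $\cO$-linear isometry $H_h\otimes\cO\cong\mathcal{H}\otimes\cO$. Then \eqref{eq:classes} defines a ring homomorphism
$$R_h\rightarrow\HH^*(B;\cO).$$
It sends $\kappa_c$ to $\pi_!(c)$, where $e$ is read as the vertical Euler class. It is compatible with stabilization of the bundle.
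\end{lemma}

\begin{proof}
Let $s$ be the section given by the center of $D$, let $I\subset\HH^*(E;\cO)$ be the kernel of $s^*$, and let $\nu=s_!(1)$. The normal bundle of $s$ is trivial, so $\nu$, $p_1$ and $e$ lie in $I$. Moreover $\nu I=0$. In the Serre spectral sequence of $(E,s(B))$ only the rows $2$ and $4$ are non-zero. Thus each $v\in H_h$ lifts uniquely to $I$, and $\HH^*(E;\cO)$ is free over $\HH^*(B;\cO)$ with basis $1,z_i,\nu$. The dual basis for the pairing $\pi_!(xy)$ is $\nu,z^i,1$.

The quotient $I/(\nu)\cong\HH^*(B;\cO)\otimes H_h$ is a commutative associative algebra. The pairing descends to it and extends the intersection form. So the product of $u$ and $v$ in this algebra is $\sum\mu(u,v,z_i)z^i$, which proves \eqref{eq:assoc}, and the class of $p_1$ is $\sum p(z_i)z^i$. The class of the diagonal in $E\times_BE$ is
$$1\otimes\nu+\sum_iz_i\otimes z^i+\nu\otimes1.$$
Restricting it to the diagonal gives $e=2\nu+\sum z_iz^i$. Hence $\kappa_c$ maps to $\pi_!(c)$.

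In the stabilized bundle the classes from the new summand are supported in a trivial subbundle, away from the classes in $H_h$. So $\mu$ and $p$ are extended by zero.
\end{proof}

For bundles with trivial monodromy we take $\cO=\QQ$. The classes $\kappa_{\cL_i}$, $i\geq2$, then map to zero by the signature theorem. Dualizing and passing to the colimit we obtain a $\Gamma$-equivariant map of coalgebras
\begin{equation} \label{eq:Psi}
\Psi\colon\HH_*(BT)\rightarrow A_*.
\end{equation}
The target is algebraic, being a submodule of $\Sym(\Sym^3H\oplus H)$.

\subsection{Invariants}

\begin{lemma} \label{lemma:invariants}
For $h\geq g+3$, the ring homomorphism $F_g\rightarrow R_h$ given by $\pi_!(c)\mapsto\kappa_c$ maps onto the invariants of $\Gamma_h\cap\Gamma_{>g}$.
\end{lemma}

\begin{proof}
Let $H'$ be the orthogonal complement of $H_g$ in $H_h$. The invariants in question are those of the reductive group $\OO(H')$, so they lift to the polynomial ring. By the first fundamental theorem of invariant theory, they are spanned by products of the generators in which some arguments lie in $H_g$ and the others are contracted in pairs over dual bases of $H'$. A contraction over $H'$ is the difference of a contraction over $H_h$ and one over $H_g$. So it suffices to consider contractions over $H_h$. They are removed one at a time by the identities
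$$\sum_i\kappa_{cz_i}\kappa_{z^ic'}=\kappa_{cc'},\qquad\sum_i\kappa_{cz_iz^i}=\kappa_{ce},$$
which hold for non-constant monomials $c$ and $c'$ by the definition of $\kappa$. What remains is a product of classes $\kappa_c$ with $c$ in \eqref{eq:Theta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homology}]
By Proposition \ref{prop:algebraic} and Theorem \ref{thm:borel}, the homology spectral sequence of \eqref{eq:fibration} has $E^2=\HH_*(\Gamma_{>g})\otimes\HH_*(BT)_{\Gamma_{>g}}$. Dually,
$$E_2=\QQ[x_1,x_2,\ldots]\otimes\HH^*(BT)^{\Gamma_{>g}}\Longrightarrow F_g.$$
The classes $\cL_i$ are non-zero in $\QQ[p_1,e]$. So the $x_i$ map to part of a system of polynomial generators of $F_g$, and $F_g$ is a free $\QQ[x_1,x_2,\ldots]$-module.

We claim that the edge map $F_g/(x_1,x_2,\ldots)\rightarrow E_2^{0,*}$ is an isomorphism. Suppose this holds in degrees less than $q$. Then a basis of $E_2^{0,<q}$ lifts to part of a module basis of $F_g$. A non-zero differential out of $E^{0,q}$ would give a relation among these lifts, so the edge map is onto in degree $q$. The part of $F_g^q$ of positive filtration is spanned by multiples of these lifts by polynomials in the $x_i$ of positive degree. So the edge map is also injective in degree $q$.

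It follows that the composite
$$\HH_*(BT)_{\Gamma_{>g}}\stackrel{\Psi}{\longrightarrow}(A_*)_{\Gamma_{>g}}\longrightarrow\big(F_g/(x_1,x_2,\ldots)\big)^\vee$$
is an isomorphism. The second map is injective by Lemma \ref{lemma:invariants}. Hence the first is an isomorphism for every $g$, and Lemma \ref{lemma:detect} shows that $\Psi$ is an isomorphism.
\end{proof}

\section{Rational homotopy groups of $\Diff_D(M_\infty)$} \label{sec:homotopy}

\subsection{Koszul duality}
For a simply connected cocommutative graded coalgebra $K$, let $\fg(K)$ be the homology of Quillen's Lie construction on $K$ \cite{Quillen}. Its universal enveloping algebra is $\Cotor^K(\QQ,\QQ)$. It is graded by word length and by the internal degree inherited from $K$. The \emph{degree} of an element is its internal degree minus its length. The degree is at least the length, and the part where they are equal is called the \emph{diagonal}. If $K$ is concentrated in even degrees, then the diagonal is the Lie algebra generated by $K_2$, with relations the image of the reduced coproduct on $K_4$. For $K=A_*$ it is $\ft$.

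Let $Z$ be a simply connected space. Filtering the cobar construction of $C_*(Z)$ by length gives the Eilenberg--Moore spectral sequence. By Quillen's theory it is the universal enveloping algebra of a convergent spectral sequence of Lie algebras
\begin{equation} \label{eq:quillen}
E^2=\fg(\HH_*(Z))\Longrightarrow\pi_*(\Omega Z)\otimes\QQ.
\end{equation}
The differential $d^j$ raises length by $j$ and lowers degree by one.

\begin{theorem}[Kupers, Randal-Williams \cite{KRW3}; see also \cite{FNW}] \label{thm:koszul}
For a split quadratic space of dimension $2h$, let $S$ be the commutative algebra generated by the $\mu(u,v,w)$, in weight one, subject to \eqref{eq:assoc}. Given $n$, for all sufficiently large $h$ we have $\Ext_S^{s,t}(\QQ,\QQ)=0$ when $s\neq t$ and $t\leq n$.
\end{theorem}

In \cite{KRW3} this is the algebra of twisted Miller--Morita--Mumford classes of powers of the Euler class. Its symplectic counterpart, which governs the Torelli Lie algebra, differs from it by transposition of Young diagrams.

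The ring $R_g$ is the tensor product of such an algebra with the polynomial ring on the $p(v)$. Over $\CC$ the space $H$ is an increasing union of split subspaces of even dimension, and $\fg$ commutes with increasing unions. Therefore
\begin{equation} \label{eq:diagonal}
\mbox{$\fg(R_*)$ is concentrated on the diagonal.}
\end{equation}

\subsection{Removing the signature relations}
The relations $\kappa_{\cL_i}$ with $i\geq3$ are not quadratic, and they could support differentials in \eqref{eq: quillen}. To exclude this, we map the chains on $BT$ to a complex whose homology is $R_*$ in a range.

Fix $n$, and choose $g\geq3$ as in Theorem \ref{thm:borel}. Let $\cB$ be the classifying space of the preimage of $\Gamma_g$ in $\Diff_D(M_\infty)$. It is covered by $BT$. Let $\cO$ be the ring of regular functions on $\OO_{g,g}$, viewed as a local system on $\cB$ by translation. It is the sum of finite dimensional isotypic components $\cO_\lambda$. Put
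$$\widehat{C}=\prod_\lambda C_*(\cB;\cO_\lambda^\vee).$$
We complete the tensor powers of $\widehat{C}$ by taking the product over all tuples of indices. Each $\cO_\lambda\cdot\cO_{\lambda'}$ lies in finitely many components, so multiplication in $\cO$ and the Alexander--Whitney map give $\widehat{C}$ a coassociative diagonal with values in its completed tensor square. Evaluation at $1\in\OO_{g,g}$ gives a map of coalgebras $C_*(BT)\rightarrow\widehat{C}$, and the base point of $BT$ gives a coaugmentation.

\begin{lemma} \label{lemma:completion}
In degrees at most $n$, only finitely many factors of $\widehat{C}$ have non-zero homology, and $\HH_*(BT)\rightarrow\HH_*(\widehat{C})$ is identified with the inclusion of coalgebras $A_*\subset R_*$. Moreover, the graded dual $R_*^\vee$ is a free module over $\QQ[\kappa_{\cL_2},\kappa_{\cL_3},\ldots]$.
\end{lemma}

\begin{proof}
We work in degrees at most $n$. By Theorems \ref{thm:homology} and \ref{thm:borel}, the Serre spectral sequences of $BT\rightarrow\cB\rightarrow B\Gamma_g$ with coefficients in the $\cO_\lambda^\vee$ have product
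$$E^2=\HH_*(\Gamma)\otimes\prod_\lambda(A_*\otimes\cO_\lambda^\vee)_{\Gamma_g}\cong\HH_*(\Gamma)\otimes A_*.$$
The last isomorphism is Frobenius reciprocity. Only finitely many $\lambda$ occur, because $A_q$ is contained in a finite sum of tensor powers of $H$. The $E^2$-term is concentrated in even degrees, so the spectral sequences collapse. Hence
$$\HH_*(\widehat{C})^\vee=\bigoplus_\lambda\HH^*(\cB;\cO_\lambda)$$
is a free $\QQ[x_1,x_2,\ldots]$-module, and its quotient by $(x_1,x_2,\ldots)$ is $A_*^\vee$.

The space $\cB$ is the homotopy colimit of the corresponding spaces $\cB_h$ for $\Diff_D(M_h)$, $h\geq g$. On $\cB_h$ the tautological matrix with entries in $\cO$ trivializes $\mathcal{H}\otimes\cO$. Lemma \ref{lemma:relations} gives compatible ring maps $R_h\rightarrow\HH^*(\cB_h;\cO)$, and hence a map of coalgebras $\HH_*(\widehat{C})\rightarrow R_*$ extending $\Psi$. Its dual
$$R_*^\vee\rightarrow\HH_*(\widehat{C})^\vee$$
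is linear over $\QQ[x_1,x_2,\ldots]$, with $x_i$ acting on the source by $\kappa_{\cL_{i+1}}$. By \eqref{eq:A}, it is an isomorphism modulo $(x_1,x_2,\ldots)$. As the target is free, it is an isomorphism by the graded Nakayama lemma. The last assertion follows because $n$ was arbitrary.
\end{proof}

\begin{lemma} \label{lemma:extension}
There is an exact sequence
$$0\rightarrow\bigoplus_{i\geq2}\QQ y_i\rightarrow\fg(A_*)\rightarrow\fg(R_*)\rightarrow0,$$
where $y_i$ has length $2$ and degree $4i-6$.
\end{lemma}

\begin{proof}
Consider the Koszul complexes $K_h=R_h\otimes\Lambda(\eta_2,\eta_3,\ldots)$ with $d\eta_i=\kappa_{\cL_i}$. By the freeness in Lemma \ref{lemma:completion}, the map $A_*\rightarrow\colim_hK_h^\vee$ is a quasi-isomorphism. The $\kappa_{\cL_i}$ are decomposable in $R_h$. So a minimal model of $K_h$ is obtained from one of $R_h$ by adjoining the generators $\eta_i$, of homological degree $1$ and internal degree $4i-4$. The homology of the Lie construction is dual to the space of generators of the minimal model. This gives the exact sequence for $K_h^\vee\rightarrow R_h^\vee$, naturally in $h$, and we pass to the colimit.
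\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider \eqref{eq:quillen} for $Z=BT$. By Theorem \ref{thm:homology}, Lemma \ref{lemma:extension} and \eqref{eq:diagonal}, the $E^2$-term is the sum of the diagonal $\ft$, which contains $y_2$, and the lines $\QQ y_i$ for $i\geq3$. The diagonal consists of permanent cycles, since the degree is never smaller than the length. The only possible differentials are therefore
$$d^jy_i=z,\qquad z\in\ft_l,\quad l=4i-7\geq5.$$

Suppose that this is the first non-zero differential, and form $\widehat{C}$ with $n\geq2l$. The map $C_*(BT)\rightarrow\widehat{C}$ induces a map from the Eilenberg--Moore spectral sequence to that of the completed cobar construction of $\widehat{C}$. By Lemma \ref{lemma:completion}, the $E^2$-term of the latter is the enveloping algebra of $\fg(R_*)$ in internal degrees at most $2l$. There it vanishes off the diagonal. Consequently $y_i$ maps to zero, and no differential hits the diagonal in degree $l$. By naturality, $z$ maps to zero in $\fg(R_*)$. But $\fg(A_*)\rightarrow\fg(R_*)$ is injective in lengths other than $2$, so $z=0$.

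Thus \eqref{eq:quillen} collapses. The diagonal is the last stage of the filtration in each degree, so $\ft$ is a Lie subalgebra of $\pi_*(T)\otimes\QQ$. It is the subalgebra generated by $\pi_1$. The quotient has basis $y_3,y_4,\ldots$, in degrees $6,10,\ldots$.

For the statement at finite $g$, note that $g\mapsto\overline{\pi}_k(M_g)$ is a finitely generated $\FI$-module, by Theorem \ref{thm:finite} and Lemma \ref{lemma:FI}(ii). After tensoring with $\QQ$, it maps onto the quotient by $\ft_k$ for large $g$. The kernel of the map to this quotient is a finitely generated $\FI$-module over $\QQ$ with colimit $\ft_k$, and so is $g\mapsto(\ft_g)_k$. The two agree for large $g$ by Lemma \ref{lemma:FI}(ii), whose proof applies equally over $\QQ$.
\end{proof}

The first line of \eqref{eq:low} is immediate. For the second, $(\ft_g)_2$ is dual to the space of quadratic relations of $A_g$. The relations \eqref{eq:assoc} span the image of
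$$S_{2,2}H_g=\ker(\Sym^2\Sym^2H_g\rightarrow\Sym^4H_g)$$
under $(tu)(vw)\mapsto\langle t*u,v*w\rangle$. In the colimit the dual map $\Sym^2\Sym^3H\rightarrow\Sym^2\Sym^2H$ is onto, since for large $i$ it sends $(tua_i)(vwb_i)$ to a non-zero multiple of $(tu)(vw)$. The relation $\kappa_{\cL_2}$ is the only one that involves $p$, and it contributes the summand $\QQ$.

\begin{remark}
Let $\gamma_i$ act by $-1$ on the $i$'th summand. Then $(\gamma_3-1)(\gamma_2-1)(\gamma_1-1)$ is non-zero on $\Sym^3H\subset\HH_2(BT)$. By the proof of Proposition \ref{prop:degree}, the corresponding space $J$ with three colors is not simply connected. So the high dimensional connectivity $r-2$ does fail in dimension four, although the exponential bound in Theorem \ref{thm:disjunction} is surely not optimal.
\end{remark}

Our arguments use an uncontrolled number of stabilizations in Lemma \ref{lemma:realize}, and they give no estimate for how large $g$ must be in Theorem \ref{thm:main}. They also say nothing about the kernel of $\pi_k\Diff_D(M)\rightarrow\overline{\pi}_k(M)$, beyond the fact that it is infinitely generated whenever $\pi_k\Diff_D(M)$ is.

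\end{document}
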